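\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bDD}{\mathfrak{D}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
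\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\N}{N}

\title{Stable rationality of $\fS_6$-invariant quartic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every reduced $\fS_6$-invariant quartic threefold becomes rational after multiplication by~$\P^6$.
All but four of these quartics are irrational by a theorem of Beauville,
and the question whether they are stably rational was raised by Cheltsov, Kuznetsov, and Shramov.
For the proof we fiber the quartics into cubic surfaces, show that universal torsors over affine parts of such surfaces are rational,
and use a pencil of curves of genus one to relate the quartics to singular cubic threefolds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{section:intro}

Let $\Bbbk$ be an algebraically closed field of characteristic zero, and write $\bp_k=x_1^k+\ldots+x_6^k$.
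The symmetric group $\fS_6$ acts on the hyperplane $\P^4=\{\bp_1=0\}\subset\P^5$ and preserves the quartic threefolds
\begin{equation*}
X_t=\{\bp_4=t\bp_2^2\}\subset\P^4,\qquad t\in\Bbbk.
\end{equation*}
These are the {\sf $\fS_6$-invariant quartics}. By a result of van der Geer~\cite{Geer},
the singular locus of $X_t$ consists of $30$ nodes, unless $t$ belongs to the set
\begin{equation*}
\bDD=\left\{\frac14,\frac12,\frac16,\frac7{10}\right\}.
\end{equation*}
The four special members, among which are the Igusa quartic $X_{1/4}$ and the Burkhardt quartic $X_{1/2}$,
are rational; see~\cite[\S4.3]{CKS} for a proof and for the history.
All other members are irrational, as was shown by Beauville~\cite{Beauville}.

Cheltsov, Kuznetsov, and Shramov~\cite{CKS} studied this pencil by lifting it to the {\sf Coble fourfold}~$\cY$,
the double cover of $\P^4$ with equation $x_0^2=\bp_4-\frac14\bp_2^2$. The divisor
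\begin{equation*}
\cX_\tau=\left\{x_0+\frac{\tau}{2}\,\bp_2=0\right\}\subset\cY
\end{equation*}
is isomorphic to $X_t$ with $t=(\tau^2+1)/4$. There is one more divisor $\cX_\infty=\{\bp_2=0\}$ in this pencil.
It is a double quadric, and it is irrational as well~\cite{PS}.
In~\cite{CKS} all these threefolds were shown to be unirational and birational to conic bundles over the quintic del Pezzo surface,
and at the end of~\cite[\S4.2]{CKS} it was asked whether the irrational quartics $X_t$ are stably rational.
Our main result answers this question for all values of the parameter.

\begin{theorem}\label{theorem:main}
For every $t\in\Bbbk$ the variety $X_t\times\P^6$ is rational, and so is $\cX_\infty\times\P^6$.
In particular, the quartics $X_t$ with $t\notin\bDD$ and the double quadric $\cX_\infty$ are stably rational but not rational.
\end{theorem}

Most of what is known about stable rationality of irrational threefolds goes in the opposite direction.
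A very general quartic double solid~\cite{Voisin}, quartic threefold~\cite{CTP}, or cubic threefold~\cite{EGS} is not stably rational.
The first stably rational irrational threefolds were constructed by Beauville, Colliot-Th\'el\`ene, Sansuc, and Swinnerton-Dyer~\cite{BCSS}.
Recently Tschinkel and Zhang~\cite{TZ} found further examples, including some smooth cubic threefolds.
In both papers the threefold is fibered over $\P^1$, and the generic fiber is birational to a quartic del Pezzo surface
which is already stably rational over the function field of the base.

The reason behind Theorem~\ref{theorem:main} is different. We fiber $X_t$ over $\P^1$ into cubic surfaces.
For $t\notin\bDD$ the generic fiber is \emph{not} stably rational over $\Bbbk(\P^1)$, see Remark~\ref{remark:fiber}.
However, it is stably birational to another cubic surface over the same field, and the total space of the second fibration is a rational threefold.
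Note also that the quartics $X_t$ are not birational to smooth cubic threefolds, see~\cite[\S4.2]{CKS}.

The comparison of the two cubic surfaces rests on two results valid over an arbitrary field $K$ of characteristic zero.
By an {\sf Eckardt surface} we mean a smooth cubic surface $S\subset\P^3$ given as the closure of an affine surface
\begin{equation}\label{eq:eckardt}
S^\circ=\{\eta^2=F(x,y)\}\subset\Aff^3,
\end{equation}
where $F\in K[x,y]$ has degree $3$. We call $S$ {\sf cyclic} if for some $l\in K[x,y]$ of degree at most one
the curve $F=l^2$ is a union of three lines over $\bar K$, on which the Galois group acts by even permutations.

\begin{theorem}\label{theorem:torsor}
Let $S$ be a cyclic Eckardt surface over $K$. Then every universal torsor over $S^\circ$ that has a $K$-point is a $K$-rational variety of dimension~$6$.
\end{theorem}

Rationality of universal torsors with a point was suggested by Colliot-Th\'el\`ene and Sansuc~\cite[\S2.8]{CTS87}.
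For quartic del Pezzo surfaces it is the main theorem of~\cite{TZ}.
Our proof is independent of~\cite{TZ}, and consists of linear algebra with $3\times3$ matrices.

To state the second result, take an Eckardt surface $S'$ defined by a polynomial $F_1+F_2+F_3$, where $F_i(x,y)$ is homogeneous of degree $i$. Assume that
\begin{equation}\label{eq:assumptions}
\begin{gathered}
\text{the forms $F_1$ and $y$ are linearly independent, neither of them}\\
\text{divides $F_3$, and the monomial $x^3y$ does not appear in $F_1F_3$.}
\end{gathered}
\end{equation}
The last condition is only a normalization, since one can add a multiple of $y$ to $x$.
Put $F_i(s)=F_i(s,1)$, and define $c_0,c_2,c_3,c_4\in K[a]$ and a polynomial $\Delta$ by
\begin{equation}\label{eq:Q-Delta}
\begin{aligned}
Q(s)&=F_1(s)F_3(s)+aF_2(s)+a^2=c_0s^4+c_2s^2+c_3s+c_4,\\
\Delta(Z)&=Z(Z-c_2)^2-4c_0c_4Z+c_0c_3^2.
\end{aligned}
\end{equation}
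Then $a^{-3}\Delta(Z)$ is a cubic polynomial in $Z/a$ and $1/a$. We call the cubic surface
\begin{equation}\label{eq:jacobian-surface}
\eta^2=a^{-3}\Delta(Z)
\end{equation}
with affine coordinates $Z/a$, $1/a$, $\eta$ the {\sf Jacobian surface} of $S'$.
It is birational to the Jacobian fibration of the pencil of curves $F_1=ay^2$ on $S'$, which is a Halphen pencil of index two.

\begin{theorem}\label{theorem:halphen}
Let $S'$ be a cyclic Eckardt surface satisfying~\eqref{eq:assumptions}.
Suppose that its Jacobian surface $S$ is also a cyclic Eckardt surface.
Then $S\times\P^6$ and $S'\times\P^6$ are birational over~$K$.
\end{theorem}

\smallskip
The paper is organized as follows.
In~\S\ref{section:torsors} we prove Theorem~\ref{theorem:torsor}, and in~\S\ref{section:halphen} we prove Theorem~\ref{theorem:halphen}.
In~\S\ref{section:fibrations} we show that the irrational threefolds $\cX_\tau$ are fibered into cyclic Eckardt surfaces.
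In~\S\ref{section:rationality} we recognize these as the Jacobian surfaces of hyperplane sections of singular cubic threefolds,
and deduce Theorem~\ref{theorem:main}.

\smallskip
A bar denotes base change to an algebraic closure, and $\omega\in\Bbbk$ is a primitive cubic root of unity.
Indices that run through $\{1,2,3\}$ are taken modulo~$3$.

\section{Universal torsors over cyclic Eckardt surfaces}
\label{section:torsors}

In this section and the next one we work over a field $K$ of characteristic zero.

\subsection{Lines and torsors}

The closure $S$ of the surface~\eqref{eq:eckardt} is smooth if and only if the projective cubic curve $F=0$
is smooth and transversal to the line at infinity.
In this case $\bar S\setminus\bar S^\circ$ consists of three lines $L_1,L_2,L_3$ meeting at an Eckardt point $\mathbf{e}\in S(K)$.
Their classes are linearly independent, so all invertible functions on $\bar S^\circ$ are constant.
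Setting $M=\Pic(\bar S^\circ)$, we have an exact sequence of Galois modules
\begin{equation}\label{eq:pic}
0\to\bigoplus\ZZ L_i\to\Pic(\bar S)\to M\to0.
\end{equation}
The other $24$ lines of $\bar S$ will be called {\sf affine lines}.
They lie in pairs over those lines of the $(x,y)$-plane on which $F$ is a square,
and the involution $\eta\mapsto-\eta$ interchanges the lines in each pair.

\begin{lemma}\label{lemma:lattice}
The group $M$ is free of rank $4$ and is generated by the classes of affine lines.
If $M'$ is the same group for another Eckardt surface, then every homomorphism $M'\to M$
that takes classes of affine lines to classes of affine lines is an isomorphism.
\end{lemma}

\begin{proof}
In a suitable standard basis $\ell,e_1,\ldots,e_6$ of $\Pic(\bar S)$ one has $L_i=\ell-e_{2i-1}-e_{2i}$.
These classes span a primitive sublattice, whose orthogonal complement is a root lattice of type $\mathrm{D}_4$.
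So the orthogonal projection identifies $M$ with the dual lattice~$\mathrm{D}_4^\vee$.
An affine line $L$ meets exactly one of the lines $L_i$, and its projection $L-\frac12(L_{i+1}+L_{i+2})$ has square $-1$.
Two affine lines with the same projection have negative intersection number, hence coincide.
Thus the affine lines give all $24$ minimal vectors of $M$. These generate $M$ and again form a root system of type $\mathrm{D}_4$.

Let $r_0,\ldots,r_3$ be simple roots of this system in $M'$, with $r_0$ the central one.
The Gram matrix of $r_0,\ldots,r_3$ is determined by the squares of the roots $r_0$, $r_i$, $r_0+r_i$, and $r_0+r_i+r_{i+1}$, where $1\leqslant i\leqslant 3$.
Hence a homomorphism as in the statement is an isometric embedding. It is surjective because the two lattices have the same discriminant.
\end{proof}

We recall the facts about torsors that will be used.
Let $T$ be a $K$-torus with character lattice $\widehat T$, and let $V$ be a smooth geometrically integral variety
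such that all invertible functions on $\bar V$ are constant. There is an exact sequence
\begin{equation}\label{eq:type}
0\to H^1(K,T)\to H^1(V,T)\to\Hom_{\Gal(\bar K/K)}\big(\widehat T,\Pic(\bar V)\big),
\end{equation}
and the last map is surjective if $V(K)\neq\varnothing$; see~\cite[Theorem~1.5.1 and \S2.2]{CTS87}.
The image of a torsor $\cT$ under this map is its {\sf type}.
The torsor is {\sf universal} if its type is an isomorphism, which we then use to identify $\widehat T$ with $\Pic(\bar V)$.
The divisor of a semi-invariant function on $\bar\cT$ comes from a divisor on $\bar V$ whose class lies in the image of the type.

Suppose that $V$ is projective. For a field $L\supset K$ and a point $P\in V(L)$ let $\theta(P)\in H^1(L,T)$ be the class of the fiber of $\cT$ over $P$.
By means of corestriction, $\theta$ extends to zero-cycles, and gives the {\sf evaluation map}
\begin{equation*}
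\theta\colon\CH_0(V_L)\to H^1(L,T),
\end{equation*}
see~\cite[Proposition~12]{CTS77}. For $\xi\in H^1(L,T)$ we denote by $\cT^\xi$ the torsor over $V_L$ with class $[\cT]-\xi$.
It has an $L$-point if and only if $\xi\in\theta(V(L))$.

\subsection{Matrices with prescribed diagonal and spectrum}

From now until the end of~\S\ref{section:torsors} the Eckardt surface $S$ is cyclic.
Let $B$ be the cubic \'etale $K$-algebra corresponding to the three components of the curve $F=l^2$.
We write elements of $B\otimes\bar K$ as triples $b=(b_1,b_2,b_3)$, and denote the norm and the trace by $\N$ and $\tr$.
Since the Galois group permutes the indices cyclically, every construction invariant under cyclic permutations is defined over $K$.
This applies, for instance, to the automorphism $\sigma$ of $B$ given by $\sigma(b)_i=b_{i+1}$,
and to the determinant of three elements of $B$ regarded as column vectors.

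By assumption $F-l^2$ is a constant multiple of $\N(w)$, where $w\in B[x,y]$ has degree one.
The linear parts of $w_1,w_2,w_3$ are pairwise independent, so after multiplying $w$ by an invertible element of $B$ we may assume that $\tr w$ is constant.
Write $F=l^2-4c\N(w)$ with $c\in K^\times$. Multiplying $\eta$, $l$, and $w$ by $c$, and using $w$ as a coordinate, we bring $S^\circ$ to the form
\begin{equation}\label{eq:normal-form}
\eta^2=l^2-4w_1w_2w_3,\qquad \tr w=\kappa,\qquad l=\tr(dw)+\kappa',
\end{equation}
where $d\in B$ and $\kappa,\kappa'\in K$. We keep the notation $F$ for $l^2-4w_1w_2w_3$.
Because the curve $F=0$ is smooth,
\begin{equation}\label{eq:no-common-zero}
\text{the functions $w_i$, $w_{i+1}$, and $l$ have no common zero in the plane $\tr w=\kappa$.}
\end{equation}
Consider the cubic polynomial
\begin{equation*}
\chi(z)=\N(d-z)+\kappa z+\kappa'\in K[z].
\end{equation*}

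\begin{lemma}\label{lemma:twelve}
The polynomial $\chi$ is separable. The affine lines of $S$ lie over the twelve lines
\begin{equation*}
w_i=0\qquad\text{and}\qquad w_i=(d_{i+1}-z)(d_{i+2}-z),
\end{equation*}
where $i\in\{1,2,3\}$ and $z$ runs through the roots of $\chi$.
\end{lemma}

\begin{proof}
Let $z$ be a root, and put $\delta_i=d_i-z$. Then $l=\sum\delta_iw_i-\delta_1\delta_2\delta_3$.
So on the line $w_1=\delta_2\delta_3$ we have
\begin{equation*}
l=\delta_2w_2+\delta_3w_3,\qquad F=(\delta_2w_2-\delta_3w_3)^2,
\end{equation*}
and similarly for the other indices.
If $z$ were a multiple root, then $\sum\delta_{i+1}\delta_{i+2}=\kappa$, and the point $w_i=\delta_{i+1}\delta_{i+2}$ would lie in our plane.
At this point $F$ would vanish to order two along three different lines, which contradicts smoothness.

Clearly $F$ is also a square on the line $w_1=0$. It remains to see that the four listed lines parallel to it are distinct.
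By~\eqref{eq:no-common-zero} the functions $w_2$ and $w_3$ have no common zero on the line $w_1=\delta_2\delta_3$.
So they are linearly independent there, and the restriction of $l$ determines $z$.
Finally, if $\delta_2=0$ or $\delta_3=0$, then $l$ is a multiple of $w_3$ or $w_2$ on the line $w_1=0$, which is excluded by~\eqref{eq:no-common-zero}.
\end{proof}

We regard $K$-linear endomorphisms $C$ of $B$ as $3\times3$ matrices $(C_{ij})$ over $\bar K$, and elements of $B$ as diagonal matrices.
Suppose that $C_{ii}=d_i$ for all $i$, and put $w_i=C_{i+1,i+2}C_{i+2,i+1}$. Expanding the determinant, for every $\rho\in B\otimes\bar K$ we get
\begin{equation}\label{eq:det}
\det(C-\rho)=\N(d-\rho)+\tr(\rho w)+\big(C_{12}C_{23}C_{31}+C_{21}C_{32}C_{13}-\tr(dw)\big).
\end{equation}
Let $\cV$ be the variety of all $C$ with diagonal $d$ and with $\det(C-z)=\chi(z)$.
The latter condition means that $\tr w=\kappa$ and that the last summand in~\eqref{eq:det} equals $\kappa'$.
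Therefore, the functions $w_i$ together with
\begin{equation*}
\eta=C_{12}C_{23}C_{31}-C_{21}C_{32}C_{13}
\end{equation*}
define a morphism $\cV\to S^\circ$.
Over an algebraically closed field, descriptions of affine cubic surfaces by $3\times 3$ matrices modulo a torus
are familiar from the theory of the sixth Painlev\'e equation, cf.~\cite{Harnad,Boalch}.

Now let $A=K[z]/(\chi)$, and define
\begin{align*}
\cT^\circ&=\{(C,v)\in\cV\times B\mid\det(v,Cv,C^2v)=1\},\\
T&=\{(b,g)\in B^\times\times A^\times\mid\N(b)=\N_{A/K}(g)\}/\Gm.
\end{align*}
Here $B^\times$ and $A^\times$ are viewed as $K$-tori, and $\Gm$ is embedded diagonally.
The group $T$ is a four-dimensional torus. It acts on $\cT^\circ$ by $(C,v)\mapsto(bCb^{-1},\,b\,g(C)^{-1}v)$.

\begin{lemma}\label{lemma:universal}
The morphism $\cT^\circ\to S^\circ$ is a universal torsor under $T$.
\end{lemma}

\begin{proof}
We may work over $\bar K$. By~\eqref{eq:no-common-zero}, the surface $S^\circ$ is covered by the open subsets $l\pm\eta\ne0$ and $w_iw_{i+1}\ne0$.
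Note that $C_{12}C_{23}C_{31}=(l+\eta)/2$ and $C_{21}C_{32}C_{13}=(l-\eta)/2$.
Over the subset $l+\eta\neq0$, conjugation by a unique element of $B^\times/\Gm$ makes $C_{12}=C_{23}=1$,
and then the other entries are uniquely determined regular functions of $w$ and~$\eta$.
Over the subset $w_2w_3\ne0$ the same holds with the normalization $C_{12}=C_{31}=1$. The remaining subsets are similar.
Thus $\cV\to S^\circ$ is a torsor under $B^\times/\Gm$.
Since $\chi$ is separable, cyclic vectors of $C$ form an $A^\times$-torsor over $\cV$.
The element $(b,g)$ multiplies $\det(v,Cv,C^2v)$ by $\N(b)/\N_{A/K}(g)$, so $\cT^\circ$ is a $T$-torsor.

Both $\widehat T$ and $M$ are free of rank $4$. Hence it suffices to show that the image of the type contains all affine lines.
Decompose $v$ into a sum of eigenvectors $v^{(z)}$ of $C$, and let $\phi^{(z)}$ be the dual basis.
The functions $C_{ij}$, $v_i^{(z)}$, and $\phi_i^{(z)}$ are semi-invariant, so they define effective divisors on $S^\circ$.
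The product $v_i^{(z)}\phi_i^{(z)}$ is a diagonal entry of the projector onto an eigenline,
and is therefore a non-zero constant multiple of the principal minor
\begin{equation*}
(d_{i+1}-z)(d_{i+2}-z)-w_i
\end{equation*}
of $C-z$. Its divisor is a pair of affine lines.
Transposition of $C$ induces the involution $\eta\mapsto-\eta$ and interchanges right and left eigenlines.
So the divisors of the two factors are interchanged by this involution, and each of them is one line of the pair.
The same applies to the factorization $w_i=C_{i+1,i+2}C_{i+2,i+1}$. By Lemma~\ref{lemma:twelve} we obtain all affine lines in this way.
\end{proof}

\subsection{A rational parametrization}

The following is the key step of this section.

\begin{proposition}\label{proposition:rational}
The variety $\cT^\circ$ is $K$-rational.
\end{proposition}

We prove it by two changes of variables. For $\rho\in B$ define $\pi\in B$ by $\pi_i=\rho_{i+2}-\rho_{i+1}$. Then
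\begin{equation}\label{eq:pi}
\tr\pi=\tr(\pi\rho)=0,\qquad\tr(\pi\rho^2)=-\N(\pi).
\end{equation}
Let $\cW$ be the variety of triples $(\rho,\rho',s)\in B^3$ such that $\N(\pi)\ne0$, $\N(s)\neq0,1$, the element
\begin{equation}\label{eq:lambda}
\lambda=\frac{\rho-\N(s)\rho'}{1-\N(s)}
\end{equation}
is a scalar, and
\begin{equation}\label{eq:W}
\N(d-\rho)-\N(s)\N(d-\rho')+\big(1-\N(s)\big)(\kappa\lambda+\kappa')=0.
\end{equation}

\begin{lemma}\label{lemma:W}
The variety $\cW$ is isomorphic to an open subset of $\cT^\circ$.
\end{lemma}

\begin{proof}
Take $(C,v)\in\cT^\circ$ with $v$ invertible, and define $\rho$ by $Cv=\rho v$. Assume that $\pi$ is invertible.
The covector $\phi=\det(v,Cv,\,\cdot\,)$ has coordinates $\phi_i=\N(v)\pi_i/v_i\ne0$, so we can define $\rho'$ by $\phi C=\phi\rho'$.
The equality $\phi Cv=0$ reads $\tr(\pi\rho')=0$. In view of~\eqref{eq:pi}, there is a scalar $c$ such that $\rho'-c\rho$ is a scalar.
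Put $s=-\pi v$. Then
\begin{equation}\label{eq:volume}
\det(v,Cv,C^2v)=(\phi C)(Cv)=\N(v)\tr(\pi\rho'\rho)=c\N(s).
\end{equation}
Hence $c\N(s)=1$, and $\rho-\N(s)\rho'$ is a scalar. Assume in addition that $\N(s)\ne1$.
Both $C-\rho$ and $C-\rho'$ are degenerate, and by~\eqref{eq:det} the equality
\begin{equation}\label{eq:two-dets}
\det(C-\rho)-\N(s)\det(C-\rho')=0
\end{equation}
is exactly~\eqref{eq:W}. We have constructed a morphism from an open subset of $\cT^\circ$ to $\cW$.

Conversely, let $(\rho,\rho',s)\in\cW$. Put $v=-s/\pi$ and $c=1/\N(s)$, so that $\rho'-c\rho$ is a scalar.
In terms of $m_{ij}=\pi_iv_i^{-1}C_{ij}v_j$, the conditions $C_{ii}=d_i$, $Cv=\rho v$, and $\phi C=\phi\rho'$ become
\begin{equation*}
m_{ii}=\pi_id_i,\qquad\sum_jm_{ij}=\pi_i\rho_i,\qquad\sum_im_{ij}=\pi_j\rho'_j.
\end{equation*}
Since $\tr(\pi\rho)=\tr(\pi\rho')$, the solutions of this linear system form an affine line.
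One moves along it by adding a scalar $\vartheta$ to all $m_{i,i+1}$ and subtracting it from all $m_{i+1,i}$.
Under this operation the quantity
\begin{equation*}
\N(\pi)\tr w=\sum_i\pi_{i+2}\,m_{i,i+1}m_{i+1,i}
\end{equation*}
changes by
\begin{equation*}
-\vartheta^2\tr\pi+\vartheta\sum_{i,j}(\rho_i-\rho_j)m_{ij}
=\vartheta\tr\big(\pi\rho(\rho-\rho')\big)=\vartheta\,(c-1)\N(\pi).
\end{equation*}
As $c\neq1$, there is a unique solution $C$ with $\tr w=\kappa$, and it depends regularly on the point of $\cW$.
It satisfies~\eqref{eq:two-dets}. Comparing this with~\eqref{eq:W}, we see that the last summand in~\eqref{eq:det} equals $\kappa'$, that is, $C\in\cV$.
Finally, $(C,v)\in\cT^\circ$ by~\eqref{eq:volume}. The two constructions are mutually inverse.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{proposition:rational}}]
Consider the seven-dimensional space of endomorphisms of $B$ of the form
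\begin{equation*}
G=\lambda+g_1\sigma+g_2\sigma^2,\qquad\lambda\in K,\quad g_1,g_2\in B,
\end{equation*}
and the hypersurface $\cU$ in it defined by
\begin{equation}\label{eq:U}
\det(d-G)+\kappa\lambda+\kappa'=0.
\end{equation}
For invertible $g_1$ and $g_2$ put
\begin{equation*}
s=\sigma^{-1}(g_2/g_1),\qquad\rho'=\lambda-g_1/s,\qquad\rho=\lambda-\N(s)g_1/s.
\end{equation*}
The requirements that $g_1$ and $g_2$ be invertible, that $\N(s)\ne1$, and that $\N(\pi)\neq0$ define a non-empty open subset of pairs $(g_1,g_2)$.
Its preimage $\cU^\circ$ in $\cU$ is dense, because~\eqref{eq:U} is monic in $\lambda$ up to sign.
On $\cU^\circ$ the relation~\eqref{eq:lambda} holds, and $g_1=s(\lambda-\rho')$, $g_2=g_1\sigma(s)$.
Furthermore,
\begin{equation*}
(d-G)(1-s\sigma)=(d-\rho)-(d-\rho')s\sigma .
\end{equation*}
Since $\det(b-b'\sigma)=\N(b)-\N(b')$ for all $b,b'\in B$, taking determinants shows that~\eqref{eq:U} is equivalent to~\eqref{eq:W}.
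So $\cU^\circ$ is isomorphic to the open subset of $\cW$ where $\lambda-\rho'$ is invertible.
The variety $\cT^\circ$ is geometrically irreducible by Lemma~\ref{lemma:universal}.
By Lemma~\ref{lemma:W} we conclude that $\cU$ is irreducible and birational to $\cT^\circ$.

Now substitute $g_i=\lambda+g'_i$. The endomorphism $1+\sigma+\sigma^2$ has rank one, so for fixed $g_1'$ and $g_2'$ the equation~\eqref{eq:U} has degree at most one in $\lambda$.
The coefficient of $\lambda$ is not identically zero: for $g_2'=0$ and a scalar $g_1'=\nu$ it is a polynomial in $\nu$ with leading term $-3\nu^2$.
Therefore $(g'_1,g_2')\colon\cU\to B^2\cong\Aff^6$ is birational.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:torsor}}

To deal with the twists of $\cT^\circ$ we extend it to the projective surface, and apply the classical chord construction, cf.~\cite{Manin}.

\begin{proposition}\label{proposition:twists}
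The torsor $\cT^\circ$ extends to a $T$-torsor $\cT$ over $S$. Let $\theta$ be its evaluation map,
let $L\supset K$ be a field, and let $\xi\in H^1(L,T)$.
\begin{itemize}
\item[(i)] One has $3\xi=0$.
\item[(ii)] If $\theta(D)=2\xi$ for an effective zero-cycle $D$ of degree $2$ on $S_L$, then $\xi\in\theta(S(L))$.
\item[(iii)] If $\xi_{L'}\in\theta(S(L'))$ for a quadratic extension $L'\supset L$, then $\xi\in\theta(S(L))$.
\item[(iv)] If $\xi\in\theta(S(L))$, then $\cT^\xi$ is $L$-rational.
\end{itemize}
\end{proposition}

\begin{proof}
Let $K'$ be the splitting field of $B$; it has degree $1$ or $3$ over $K$.
Over $K'$ we can normalize an element $(b,g)$ of $T$ by $b_1=1$, and then $b_3$ is determined by $b_2$ and $g$.
So $T_{K'}\cong\Gm\times A^\times_{K'}$, and~(i) follows from Hilbert's Theorem~90 by corestriction.

We also see that $M\cong\widehat T$ is a permutation module over $K'$.
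The lines $L_i$ are permuted in the same way as the $w_i$. So $\Ext^1(M,\bigoplus\ZZ L_i)=0$ by Shapiro's lemma, and the sequence~\eqref{eq:pic} splits.
Since $\mathbf{e}\in S(K)$, there is a $T$-torsor over $S$ whose type is a splitting.
By~\eqref{eq:type}, a twist of this torsor restricts to $\cT^\circ$.

A general line through $\mathbf{e}$ in the plane at infinity cuts out the cycle $3\mathbf{e}$ on $S$.
Thus, by~(i), the map $\theta$ vanishes on the intersection of $S_L$ with any line not contained in it.
Let $D$ be as in~(ii). If $D$ is twice a point, or if it spans a line contained in $S_L$,
then it is rationally equivalent to $2P$ for some $P\in S(L)$, and $\theta(P)=\xi$ by~(i).
Otherwise the line spanned by $D$ meets $S_L$ at a residual point $P$, and $\theta(P)=-2\xi=\xi$. This proves~(ii).
To prove~(iii), apply~(ii) to the push-forward of the given $L'$-point.

Let $\theta(P)=\xi$. By Proposition~\ref{proposition:rational} there is a point $P_0\in S(K)$ with $\theta(P_0)=0$.
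We have $\theta(P+P_0)=2(-\xi)$, so~(ii) provides a point $P_1\in S(L)$ with $\theta(P_1)=-\xi$.
Let $\jmath$ be the birational involution of $S_L$ defined by the projection from $P_1$.
The generic point $\mathbf{x}$ of $S_L$ is collinear with $P_1$ and $\jmath(\mathbf{x})$, whence
\begin{equation*}
\theta(\mathbf{x})-\xi=-\theta(\jmath(\mathbf{x})).
\end{equation*}
Torsors with opposite classes have the same underlying variety.
Therefore $\cT^\xi$ is birational to $\cT_L$, and~(iv) follows from Proposition~\ref{proposition:rational}.
\end{proof}

By~\eqref{eq:type} and Lemma~\ref{lemma:universal}, every universal torsor over $S^\circ$ is the restriction of some $\cT^\xi$.
So Theorem~\ref{theorem:torsor} is a consequence of Proposition~\ref{proposition:twists}(iv).
\qed

\section{Halphen pencils and their Jacobians}
\label{section:halphen}

Let $S'$ and $S$ be as in Theorem~\ref{theorem:halphen}, and write $F=F_1+F_2+F_3$.
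We denote by $M$, $T$, $\cT$, $\theta$ and by $M'$, $T'$, $\cT'$, $\theta'$ the objects attached to $S$ and $S'$ in~\S\ref{section:torsors}.

\subsection{The generic curve of the pencil}

Consider the rational functions
\begin{equation*}
a=F_1(x,y)/y^2,\qquad s=x/y,\qquad\zeta=a\eta/y
\end{equation*}
on $S'$. We have $y=F_1(s)/a$ and $F=y^2Q(s)/a$, where $Q$ is defined in~\eqref{eq:Q-Delta}.
Hence $K(S')$ is the function field of the curve
\begin{equation*}
\Gamma\colon\quad\zeta^2=aQ(s)
\end{equation*}
over the field $E=K(a)$. On the other hand, $K(S)$ is the function field of the curve
\begin{equation*}
J\colon\quad(a^2\eta)^2=a\Delta(Z)
\end{equation*}
over $E$. We take $\Gamma$ and $J$ smooth and projective, so that there are morphisms $\Gamma\to S'$ and $J\to S$.

Since $S$ is smooth, the polynomial $\Delta$ is separable. It is the cubic resolvent of $Q$, and $c_0\ne0$ by~\eqref{eq:assumptions}.
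So $\Gamma$ has genus one. Let $h$ be the divisor $s=\infty$ on $\Gamma$; it has degree two. Let $O$ be the point $Z=\infty$ of $J$.

It is classical that $(J,O)$ is the Jacobian of $\Gamma$, see~\cite{Weil,Reid}. We recall the identification.
The functions $(s_0:s_1:s_2:\zeta)=(1:s:s^2:\zeta)$ embed $\Gamma$ into $\P^3$ as the base curve of the pencil of quadrics $\zeta^2=aq_Z$, where
\begin{equation*}
q_Z=c_0s_2^2+(c_2-Z)s_0s_2+Zs_1^2+c_3s_0s_1+c_4s_0^2.
\end{equation*}
An effective divisor of degree two on $\Gamma$ spans a line, which lies on a unique quadric of the pencil.
This identifies $\Pic^2(\Gamma)$ with the curve of rulings of these quadrics.
The determinant of the form $\zeta^2-aq_Z$ equals $a^3\Delta(Z)/4$, so the curve of rulings is $J$, and $h$ corresponds to $O$.
Subtracting $h$, we get an isomorphism of elliptic curves $J\cong\Pic^0(\Gamma)$.

\subsection{Comparison of the torsors}

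Put $E'=\bar K(a)$. All fibers of the function $1/a$ on $\bar S^\circ$ are integral, because $a^{-3}\Delta(Z)$ is a monic cubic polynomial in $Z/a$.
So restriction to the generic fiber gives
\begin{equation*}
M\cong\Pic(J_{E'})/\ZZ O\cong J(E').
\end{equation*}
Next, the curve $\Gamma\setminus h$ is mapped to $S'^\circ$. The divisor $h$ remains a single closed point over $E'$, as $ac_0$ is not a square in $E'$.
Hence pullback gives a homomorphism
\begin{equation}\label{eq:pullback}
M'\to\Pic(\Gamma_{E'})/\ZZ h.
\end{equation}
The subgroup of classes of even degree in its target embeds into $J(E')$ by the rule $D\mapsto D-\frac12(\deg D)h$.

\begin{lemma}\label{lemma:iota}
The image of~\eqref{eq:pullback} consists of classes of even degree, and the resulting map $\iota\colon M'\to J(E')\cong M$ is an isomorphism of Galois modules.
\end{lemma}

\begin{proof}
Consider an affine line of $S'$, and its projection $\Lambda$ to the $(x,y)$-plane. The restriction of $F$ to $\Lambda$ is a square.
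If $\Lambda$ passed through the origin, then both $F_1$ and $F_3$ would vanish on it, contrary to~\eqref{eq:assumptions}.
So our affine line has equations
\begin{equation*}
1+l_0(x,y)=0,\qquad\eta=l_1(x,y),
\end{equation*}
where $l_0$ and $l_1$ are linear forms over $\bar K$. Consequently,
\begin{equation*}
F-l_1^2=(1+l_0)(F_1+G_2)
\end{equation*}
for some quadratic form $G_2(x,y)$. In the coordinates $a$ and $s$ this identity becomes
\begin{equation*}
Q(s)=a\,l_1(s)^2+U(s)W(s),\qquad U=a+F_1(s)l_0(s),\quad W=a+G_2(s).
\end{equation*}
Since $l_0$ divides $F_3$, it is not proportional to $y$, so $U$ has degree two in $s$.
The pullback of the affine line to $\Gamma\setminus h$ is the divisor $D=\{U=0,\ \zeta=al_1(s)\}$, which has degree two.
This proves the first assertion.

Regard $l_1(s)$, $U$, and $W$ as linear forms in $s_0,s_1,s_2$.
Then $al_1^2+UW=q_Z$, where $Z$ is the coefficient of $s_1^2$ on the left hand side, and the quadric $\zeta^2=aq_Z$ contains the line spanned by $D$.
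The coefficients of $s_1$ in $l_1$, $U$, and $W$ do not depend on $a$.
Hence the point $D-h\in J(E')$ has coordinate $Z=Z_0+Z_1a$ with $Z_0,Z_1\in\bar K$.
This means that the corresponding curve on $\bar S^\circ$ projects birationally onto the line $Z/a=Z_1+Z_0/a$
in the plane with coordinates $Z/a$ and $1/a$. The right hand side of~\eqref{eq:jacobian-surface} is then a square on this line, so the curve is an affine line of $S$.
By Lemma~\ref{lemma:lattice} the map $\iota$ is an isomorphism. It is Galois equivariant by construction.
\end{proof}

We use $\iota$ to identify the tori $T'$ and $T$. Consider the morphism
\begin{equation*}
f\colon\Gamma\to J,\qquad f(P)=2P-h.
\end{equation*}
For a field $L\supset E$, a point $P\in\Gamma(L)$ gives an $L$-point of $S'$, and $f(P)$ gives an $L$-point of $S$.

\begin{lemma}\label{lemma:relation}
There is a class $\gamma\in H^1(K,T)$ such that
\begin{equation*}
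\theta(f(P))+\theta'(P)=\gamma_L
\end{equation*}
for every field $L\supset E$ and every $P\in\Gamma(L)$.
\end{lemma}

\begin{proof}
Let $m\in\widehat T=M=J(E')$. The type of $\cT|_J$ sends $m$ to the class $[m]-[O]$ modulo $\ZZ O$.
The type of $\cT'|_\Gamma$ sends it to $m\in\Pic^0(\Gamma)$ modulo $\ZZ h$, by the definition of $\iota$.
Geometrically $f$ is the multiplication by two composed with a translation, so that $f^*([m]-[O])=2m$.
Also, $f^*O$ is the ramification divisor of $s$, which is equivalent to $2h$.
Therefore the type of the torsor over $\Gamma$ with class
\begin{equation*}
f^*[\cT|_J]-2[\cT'|_\Gamma]
\end{equation*}
takes values in $\ZZ h$. Such a type is also the type of the torsor induced from the line bundle $\mathscr{O}_\Gamma(h)$ by a cocharacter $\Gm\to T_E$,
and the fibers of the latter torsor over $L$-points are trivial.
By~\eqref{eq:type} there is a class $\varepsilon\in H^1(E,T)$ such that $\theta(f(P))-2\theta'(P)=\varepsilon_L$ for all $L$ and $P$.
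By Proposition~\ref{proposition:twists}(i) this can be rewritten as
\begin{equation*}
\theta(f(P))+\theta'(P)=\varepsilon_L.
\end{equation*}

It remains to show that $\varepsilon$ comes from $K$. Let $s_*\in K$ be the root of $F_1(s)$.
Then $aQ(s_*)=a^2(a+F_2(s_*))$, so $\Gamma$ has a point $P_*$ over the field
\begin{equation*}
E_*=K\big(\sqrt{a+F_2(s_*)}\big).
\end{equation*}
This field is a quadratic extension of $E$, and is purely transcendental over $K$.
The points $P_*$ and $f(P_*)$ thus extend to morphisms from $\Aff^1_K$ to $S'$ and to $S$.
By~\eqref{eq:type} every $T$-torsor over $\Aff^1_K$ is constant. Hence $\varepsilon_{E_*}=\gamma_{E_*}$ for some $\gamma\in H^1(K,T)$.
The class $\varepsilon-\gamma_E$ is killed both by $2$ and by $3$, so it is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:halphen}}

Let $\cZ$ be the $T$-torsor over $S\times S'$ with class
\begin{equation*}
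\mathrm{pr}_1^*[\cT]+\mathrm{pr}_2^*[\cT']-\gamma.
\end{equation*}
It is an integral variety of dimension $8$. We show that the generic fibers of its projections to $S'$ and to $S$ are rational.

Let $L=K(S')=E(\Gamma)$, and let $P\in\Gamma(L)$ be the generic point.
The generic fiber of $\cZ\to S'$ is the torsor $\cT^\xi$ with $\xi=\gamma-\theta'(P)$.
By Lemma~\ref{lemma:relation} we have $\xi=\theta(f(P))$, so this fiber is $L$-rational by Proposition~\ref{proposition:twists}(iv).

Now let $L=K(S)=E(J)$, and let $\mathbf{x}\in J(L)$ be the generic point.
The generic fiber of $\cZ\to S$ is the torsor $(\cT')^\xi$ with $\xi=\gamma-\theta(\mathbf{x})$.
Effective divisors on $\Gamma$ in the class $\mathbf{x}+h$ are parametrized by a smooth conic over $L$.
Hence there is such a divisor $D$ over an extension $L'\supset L$ of degree at most two.
The divisor $f_*D$ on $J$ has degree two, and its sum in the group $J$ equals $2D-2h=2\mathbf{x}$.
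So $f_*D$ is linearly equivalent to $2[\mathbf{x}]$. Applying Lemma~\ref{lemma:relation} to the points of $D$, we get
\begin{equation*}
\theta'(D)=2\gamma-\theta(f_*D)=2\xi
\end{equation*}
in $H^1(L',T)$. By assertions~(ii) and~(iii) of Proposition~\ref{proposition:twists} we have $\xi\in\theta'(S'(L))$,
and by assertion~(iv) the variety $(\cT')^\xi$ is $L$-rational.

Thus $\cZ$ is birational both to $S'\times\P^6$ and to $S\times\P^6$.
\qed

\section{Cubic surface fibrations on $\fS_6$-invariant quartics}
\label{section:fibrations}

We return to the field $\Bbbk$. Fix $\tau\in\Bbbk\cup\{\infty\}$ such that $(\tau^2+1)/4\notin\bDD$, and put
\begin{equation*}
e=\frac14-\frac1{4\tau^2}.
\end{equation*}
The values $t=1/4$, $1/2$, $1/6$, and $7/10$ correspond to $e=\infty$, $0$, $1$, and $1/9$, respectively. So $e\in\Bbbk$ and
\begin{equation}\label{eq:e}
e(1-e)(1-9e)\neq0.
\end{equation}

\subsection{A web of quadrics}

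We start by constructing a conic bundle birational to $\cX_\tau$.
Unlike the Wiman--Edge curves that appear in~\cite{CKS}, its discriminant curve is reducible for every $\tau$.
The method is the usual one for quartics given by a $2\times2$ determinant of quadrics, cf.~\cite{Cheltsov}.

Introduce coordinates on $\P^4$ by
\begin{equation*}
x_{2i-1}=m_i+y_i,\qquad x_{2i}=m_i-y_i,\qquad n_i=m_{i+1}-m_{i+2},
\end{equation*}
so that $\sum m_i=\sum n_i=0$. Consider the quadratic forms
\begin{equation*}
G_i=y_i^2-n_i^2\quad(1\leqslant i\leqslant3),\qquad G_0=-\frac23\,(n_1^2+n_2^2+n_3^2).
\end{equation*}
They have finitely many common zeros, and satisfy
\begin{equation}\label{eq:igusa}
\begin{aligned}
G_1+G_2+G_3-2G_0&=\tfrac12\bp_2,\\
G_1^2+G_2^2+G_3^2-2(G_1G_2+G_2G_3+G_3G_1)&=\bp_4-\tfrac14\bp_2^2.
\end{aligned}
\end{equation}
Indeed, the first equality follows from $\sum n_i^2=3\sum m_i^2$, and both sides of the second one are equal to
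$\sum y_i^4-2\sum y_i^2y_{i+1}^2-4\sum n_{i+1}n_{i+2}y_i^2$.

For a point $A=(A_0:A_1:A_2:A_3)\in\P^3$ put $Q_A=A_0G_0+\ldots+A_3G_3$. Let $\Sigma\subset\P^3$ be the quadric surface
\begin{equation}\label{eq:Sigma}
A_1A_2+A_2A_3+A_3A_1+A_0(A_1+A_2+A_3)+(1-e)A_0^2=0.
\end{equation}
When dealing with its function field we set $A_0=1$.

\begin{lemma}\label{lemma:conic}
The field $\Bbbk(\cX_\tau)$ is isomorphic to the function field of the smooth conic
\begin{equation}\label{eq:conic-1}
\sum_{i=1}^3\Big(1+\frac1{A_i}\Big)\xi_i^2-\xi_1\xi_2-\xi_2\xi_3-\xi_3\xi_1=0
\end{equation}
over $\Bbbk(\Sigma)$.
\end{lemma}

\begin{proof}
Using~\eqref{eq:Sigma}, we find that the determinant of the form~\eqref{eq:conic-1} is
\begin{equation}\label{eq:det-1}
\frac{1+\sum A_i+\frac34\sum A_iA_{i+1}}{A_1A_2A_3}=\frac{A_1+A_2+A_3+1+3e}{4A_1A_2A_3}.
\end{equation}
So the conic is smooth.

Put $A_i'=A_i+A_0/2$ for $1\leqslant i\leqslant3$. Then
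\begin{equation*}
\Sigma=\Big\{\sum A'_iA'_{i+1}+\frac{A_0^2}{4\tau^2}=0\Big\},\qquad Q_A=\sum A_i'G_i-\frac14\,\bp_2A_0.
\end{equation*}
If $x\in\P^4$ is not a common zero of the forms $G_i$, then $\Pi_x=\{A\mid Q_A(x)=0\}$ is a plane.
Fix a ruling of $\Sigma$, and let $I$ be the variety of pairs $(x,\Lambda)$, where $x$ is such a point and $\Lambda\subset\Pi_x$ is a line of this ruling.
For $\tau\ne\infty$ the quadric $\Sigma$ is smooth. By~\eqref{eq:igusa}, the plane $\Pi_x$ is tangent to it if and only if
$\bp_4-\frac14\bp_2^2=\frac14\tau^2\bp_2^2$, and then $\Lambda$ is unique.
For $\tau=\infty$ the quadric $\Sigma$ is a cone. The plane $\Pi_x$ passes through its vertex if and only if $\bp_2=0$,
and then $\Lambda$ is found from a quadratic equation with discriminant $\bp_4-\frac14\bp_2^2$.
In both cases $I$ is irreducible and birational to $\cX_\tau$.

Write $n_i=\omega^iu_++\omega^{-i}u_-$ and $y_i=n_i+b_i$. In these coordinates $Q_A=2u_+l_A+q_A$, where
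\begin{equation*}
l_A=\sum\omega^iA_ib_i-2A_0u_-,\qquad q_A=\sum A_ib_i^2+2u_-\sum\omega^{-i}A_ib_i
\end{equation*}
are forms in $x'=(b_1,b_2,b_3,u_-)$. Eliminating $u_-$ and putting $\xi_i=A_ib_i$,
we see that over $\Bbbk(\Sigma)$ the equations $l_A=q_A=0$ define the conic~\eqref{eq:conic-1}.

Take a general point $A\in\Sigma$ and a general point $x'$ of the corresponding conic.
Let $\Lambda$ be the line of our ruling through $A$, and let $A^*$ be another point of $\Lambda$.
The forms $l_A$ and $l_{A^*}$ are not proportional, and the conic spans the plane $l_A=0$. Hence $l_{A^*}(x')\ne0$.
Setting $u_+=-q_{A^*}(x')/2l_{A^*}(x')$ we get a point $x=(u_+,x')$ with $Q_A(x)=Q_{A^*}(x)=0$, that is, a point $(x,\Lambda)$ of $I$.
From it one recovers $A$ as the only point of $\Lambda$ with $l_A(x')=0$.
We have obtained a generically injective rational map between irreducible threefolds, and it is therefore birational.
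\end{proof}

\subsection{From conics to cubic surfaces}

Let $K=\Bbbk(R)$ be the field of rational functions in one variable. Consider the polynomial
\begin{multline}\label{eq:Phi}
\Phi(\alpha,\beta)=\frac{\alpha^3}R+\beta^3+(1-6e-3e^2)(\alpha^2+\beta^2)+(2+6e^2)\alpha\beta\\
+16e^3\big((R-2)\alpha+(1-2R)\beta+4(3e-1)R\big),
\end{multline}
and let $S_e$ be the cubic surface over $K$ with affine equation $\eta^2=\Phi(\alpha,\beta)$.

\begin{proposition}\label{proposition:fibration}
There is an isomorphism $\Bbbk(\cX_\tau)\cong K(S_e)$ of fields over $\Bbbk$.
\end{proposition}

\begin{proof}
Put $\lambda=A_1$ and $\nu=A_2$, and let
\begin{equation*}
D_1=\lambda\nu+\lambda+\nu+1-e,\qquad D_2=\lambda\nu-(\lambda+\nu)^2-(1+3e)(\lambda+\nu)-4e.
\end{equation*}
By~\eqref{eq:Sigma} we have $A_3=-D_1/(\lambda+\nu+1)$. So $\Bbbk(\Sigma)=\Bbbk(\lambda,\nu)$, and the determinant~\eqref{eq:det-1} equals $D_2/(4\lambda\nu D_1)$.
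The restriction of the form~\eqref{eq:conic-1} to $\xi_3=0$ is the non-degenerate binary form
\begin{equation*}
H=\Big(1+\frac1\lambda\Big)\xi_1^2-\xi_1\xi_2+\Big(1+\frac1\nu\Big)\xi_2^2.
\end{equation*}
Put $H_1=(\lambda+1+e)\xi_1+(\nu+1+e)\xi_2$, and consider the ternary form
\begin{equation}\label{eq:conic-2}
H+2H_1\xi_3+4e(e-1)\xi_3^2.
\end{equation}
Expanding its determinant one obtains $D_1D_2/(\lambda\nu)$.
Thus the forms~\eqref{eq:conic-1} and~\eqref{eq:conic-2} have a common non-degenerate binary subform, and their determinants differ by a square.
It follows that they are isometric over $\Bbbk(\lambda,\nu)$.

On the conic defined by~\eqref{eq:conic-2} normalize the homogeneous coordinates by $\xi_2=1/\nu$, and put $R=\lambda\xi_1$.
Completing the square in $\xi_3$ and using Lemma~\ref{lemma:conic}, we see that $\Bbbk(\cX_\tau)$
is obtained from $\Bbbk(\lambda,\nu,R)$ by adjoining a square root of $H_1^2+4e(1-e)H$.
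In the variables $\lambda'=1+(1-e)/\lambda$ and $\nu'=1+(1-e)/\nu$ we have
\begin{equation}\label{eq:phi-psi}
(1-e)^2\big(H_1^2+4e(1-e)H\big)=\varphi(\lambda')R^2+\psi(\lambda',\nu')R+\varphi(\nu'),
\end{equation}
where
\begin{align*}
\varphi(z)&=\big((1+e)z-2e\big)^2+4e(z-e)(z-1)^2\\
&=4ez^3+(1-6e-3e^2)z^2+4e^2z,\\
\psi(z,z')&=2\big((1+e)z-2e\big)\big((1+e)z'-2e\big)-4e(1-e)(z-1)(z'-1)\\
&=(2+6e^2)zz'-8e^2(z+z')+4e(3e-1).
\end{align*}
After the substitution $\alpha=4eR\lambda'$, $\beta=4e\nu'$ the right hand side of~\eqref{eq:phi-psi} becomes $\Phi(\alpha,\beta)/(4e)^2$.
\end{proof}

\begin{lemma}\label{lemma:Se}
The surface $S_e$ is a cyclic Eckardt surface over $K$.
\end{lemma}

\begin{proof}
Adjoin to $K$ an element $r$ with $r^3=R$, and put $\alpha=r\alpha_1$.
The coefficients of the equation of $S_e$ become polynomials in $r$, and at $r=0$ it turns into
\begin{equation}\label{eq:special-fiber}
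\eta^2=\alpha_1^3+\beta\big(\beta^2+(1-6e-3e^2)\beta+16e^3\big).
\end{equation}
We have
\begin{equation}\label{eq:disc}
(1-6e-3e^2)^2-64e^3=(1-e)^3(1-9e).
\end{equation}
So by~\eqref{eq:e} the cubic polynomial in $\beta$ is separable, and the projective cubic surface~\eqref{eq:special-fiber} is smooth.
Hence $S_e$ is smooth.

Next, put $\alpha'=\alpha-4e^2R$, $\beta'=\beta-4e^2$, $c=4e(e-1)$, and
\begin{equation*}
l=(1-3e)(\alpha+\beta)+8e^3(1+R).
\end{equation*}
Comparing the coefficients we obtain
\begin{equation*}
\Phi-l^2=\frac{\alpha'^3}R+\beta'^3+c^3R-3c\alpha'\beta'
=\prod_{i=1}^3\Big(\frac{\alpha'}{\omega^ir}+\beta'+c\,\omega^ir\Big).
\end{equation*}
The Galois group permutes the three factors cyclically.
\end{proof}

\begin{remark}\label{remark:fiber}
The surface $S_e$ is not stably rational over $K$. Indeed, the Galois group of the field $\Bbbk((R))$ acts on $\Pic(\bar S_e)$
through the automorphism $\alpha_1\mapsto\omega\alpha_1$ of the surface~\eqref{eq:special-fiber}.
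This automorphism fixes a curve of genus one pointwise. So $H^1(\Bbbk((R)),\Pic(\bar S_e))\cong(\ZZ/3\ZZ)^2$ by~\cite{BP},
while this group vanishes for a stably rational surface.
\end{remark}

\section{Stable rationality}
\label{section:rationality}

We keep the notation of~\S\ref{section:fibrations}. Our goal is to represent $S_e$ as the Jacobian surface
of a cubic surface whose function field is purely transcendental over $\Bbbk$.

\subsection{A singular cubic threefold}

Define the constants
\begin{equation*}
n=\frac{1+3e}2,\qquad u=\frac{1-e}4,\qquad p=n^2,\qquad q=12u^2,\qquad k=4u^3(n-3u).
\end{equation*}
Then $64k=(1-e)^3(9e-1)\neq0$ and $2(q-p)=1-6e-3e^2$. So~\eqref{eq:disc} gives
\begin{equation}\label{eq:pqk}
(p-q)^2+16k=16e^3\ne0.
\end{equation}
Furthermore, put
\begin{equation*}
\delta=\frac{1+R}{1-R},\qquad\varrho=1-\delta^2=-\frac{4R}{(1-R)^2},
\end{equation*}
and note that $K=\Bbbk(\delta)$. Let $S_e'$ be the cubic surface over $K$ with affine equation
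\begin{equation}\label{eq:Se-prime}
\eta^2=(nx+2u^3)^2-4v^3+\varrho z^2(3v-z),\qquad\text{where }v=x+u^2,\quad z=2x+y.
\end{equation}
The right hand side equals $F_1+F_2+F_3$ with
\begin{equation}\label{eq:F123}
\begin{gathered}
F_1=kx,\qquad F_2=(p-q)x^2+\tfrac14q\varrho\,(2x+y)^2,\\
F_3=-4\delta^2x^3-\varrho\,(3xy^2+y^3).
\end{gathered}
\end{equation}

\begin{lemma}\label{lemma:Se-prime}
The surface $S'_e$ is a cyclic Eckardt surface satisfying~\eqref{eq:assumptions}.
The field $K(S'_e)$ is purely transcendental over $\Bbbk$.
\end{lemma}

\begin{proof}
Conditions~\eqref{eq:assumptions} are visible from~\eqref{eq:F123}.
To check smoothness, use $x$ and $z$ as coordinates, and write $\varrho=r^3$ and $z=z_1/r$.
At $r=0$ the equation~\eqref{eq:Se-prime} turns into
\begin{equation}\label{eq:special-fiber-prime}
\eta^2=x\big(k+(p-q)x-4x^2\big)-z_1^3.
\end{equation}
This defines a smooth projective cubic surface, because $k\neq0$ and~\eqref{eq:pqk} holds.
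The binary cubic form $-4v^3+\varrho z^2(3v-z)$ has discriminant $-432\varrho^2\delta^2$, which is a square in $K$.
So $S'_e$ is cyclic, with $l=nx+2u^3$.

Put $\zeta=\delta z$. The field $K(S_e')$ is generated over $\Bbbk$ by $x$, $z$, $\eta$, and $\zeta$, subject to the relation
\begin{equation*}
\eta^2+\zeta^2(3v-z)=(nx+2u^3)^2-(z-2v)^2(z+v).
\end{equation*}
So it is the function field of the irreducible cubic threefold
\begin{equation*}
w\eta^2+\zeta^2(3v-z)=w(nx+2u^3w)^2-(z-2v)^2(z+v)
\end{equation*}
in $\P^4$, where now $v=x+u^2w$. This cubic is singular at the point
\begin{equation*}
\eta=\zeta=z-2v=nx+2u^3w=0.
\end{equation*}
At least one of the coefficients $w$ and $3v-z$ of $\eta^2$ and $\zeta^2$ does not vanish there, so this point has multiplicity two.
The projection from it is a birational map to $\P^3$.
\end{proof}

\subsection{The Jacobian surface}

\begin{proposition}\label{proposition:match}
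Up to an affine change of coordinates in the plane and a rescaling of $\eta$, both defined over $K$, the Jacobian surface of $S'_e$ is $S_e$.
\end{proposition}

\begin{proof}
By~\eqref{eq:F123}, the coefficients of the quartic polynomial~\eqref{eq:Q-Delta} are
\begin{equation*}
c_0=-4k\delta^2,\quad c_2=(p-q\delta^2)a-3k\varrho,\quad c_3=\varrho\,(qa-k),\quad c_4=a^2+\tfrac14q\varrho a.
\end{equation*}
Rescale the affine coordinates by $\xi=Z/(\varrho a)$ and $\mu=k/a$. Then
\begin{equation*}
\frac{\Delta(Z)}{a^3}=\varrho\xi\big((\xi+3\mu-p)-\delta^2(\xi+3\mu-q)\big)^2
+4\delta^2\varrho\xi\,(4k+q\varrho\mu)-4\delta^2\varrho^2\mu\,(q-\mu)^2.
\end{equation*}
Apply the identities
\begin{gather*}
(U-\delta^2V)^2=\varrho\,(U^2-\delta^2V^2)+\delta^2(U-V)^2,\\
\xi(\xi+3\mu-q)^2-4q\xi\mu+4\mu(q-\mu)^2=(\xi+4\mu)(\xi+\mu-q)^2,
\end{gather*}
and use~\eqref{eq:pqk}. The result is
\begin{equation}\label{eq:intermediate}
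\frac{\Delta(Z)}{\varrho^2a^3}=\xi(\xi+3\mu-p)^2-\delta^2(\xi+4\mu)(\xi+\mu-q)^2+\frac{16e^3\delta^2}{\varrho}\,\xi.
\end{equation}
Define new affine coordinates $\alpha$ and $\beta$ by
\begin{equation*}
\xi+3\mu-p=-\frac{1+R}{4R}\,(\alpha+\beta),\qquad\xi+\mu-q=\frac{1-R}{4R}\,(\alpha-\beta).
\end{equation*}
Since $3q-p=2(1-3e)$ and $3p-q=6e(1+e)$, we have
\begin{align*}
\xi&=1-3e+\frac{(2-R)\alpha+(2R-1)\beta}{4R},\\
\xi+4\mu&=3e(1+e)-\frac{(2+R)\alpha+(2R+1)\beta}{4R}.
\end{align*}
Also, $\delta^2/\varrho=-(1+R)^2/(4R)$. So the right hand side of~\eqref{eq:intermediate} equals
\begin{equation*}
\Big(\frac{1+R}{4R}\Big)^2\Big(\xi\big((\alpha+\beta)^2-64e^3R\big)-(\xi+4\mu)(\alpha-\beta)^2\Big).
\end{equation*}
Substituting the above expressions for $\xi$ and $\xi+4\mu$ into the second factor, we get the polynomial~\eqref{eq:Phi}.
\end{proof}

\begin{remark}
The elliptic curves $\alpha_1=0$ on the surface~\eqref{eq:special-fiber} and $z_1=0$ on the surface~\eqref{eq:special-fiber-prime}
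are related by an isogeny of degree two, as one sees from~\eqref{eq:pqk}. This is what dictates the choice of the constants $n$ and $u$.
\end{remark}

\subsection{Proof of Theorem~\ref{theorem:main}}

For $t\in\bDD$ the quartic $X_t$ is rational, see~\cite[\S4.3]{CKS}.
Every other variety mentioned in the theorem is isomorphic to $\cX_\tau$ with $\tau$ as in~\S\ref{section:fibrations}.
By Lemmas~\ref{lemma:Se} and~\ref{lemma:Se-prime} and Proposition~\ref{proposition:match},
Theorem~\ref{theorem:halphen} applies to the surfaces $S_e'$ and $S_e$ over $K=\Bbbk(R)$.
Together with Proposition~\ref{proposition:fibration}, it gives isomorphisms
\begin{equation*}
\Bbbk(\cX_\tau\times\P^6)\cong K(S_e\times\P^6)\cong K(S'_e\times\P^6)
\end{equation*}
of fields over $\Bbbk$. The last field is purely transcendental over $\Bbbk$ by Lemma~\ref{lemma:Se-prime}.
The irrationality assertions are proved in~\cite{Beauville} and~\cite{PS}; see also~\cite[\S4.2]{CKS}.
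\qed

\begin{remark}
The rulings of the quadric~\eqref{eq:Sigma} are defined over $\Q(\tau)$, and the only other irrationality used
in~\S\S\ref{section:fibrations}--\ref{section:rationality} is $\omega$.
So for $(\tau^2+1)/4\notin\bDD$ the variety $\cX_\tau\times\P^6$ is rational already over the field $\Q(\omega,\tau)$,
and $\cX_\infty\times\P^6$ is rational over $\Q(\omega)$.
We do not know the smallest $N$ for which $X_t\times\P^N$ is rational.
\end{remark}

\end{document}
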